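\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathptmx,microtype}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tu}{\tilde u}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Triangulations at the critical threshold]
{Triangulations inside convex polygons at the critical threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Keep each diagonal of a convex $n$-gon independently with probability $p$.
Triangulations appear at a constant threshold $p_c$, the critical point of
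Catalan percolation. Are they already there at $p=p_c$?

Earlier work bounds the value of $p_c$. Most recently, Kolesnik, Zakharov and
Zhukovskii proved that $p_c<1/2$. In oriented percolation, which is a
restriction of the model, there is no percolation at the critical point.

We show that Catalan percolation has a discontinuous phase transition. At $p_c$,
the probability of a triangulation does not tend to $0$, and in the model on
$\Z$ every vertex has infinite degree. We also show that the critical window has
polynomially small width. The proofs combine ear clipping with the rotational
symmetry of the polygon.
\end{abstract}

\maketitle

\section{Introduction}\label{S_intro}

Declare each diagonal of a convex $n$-gon {\it open} independently with
probability $p$. Let $\varphi_n=\varphi_n(p)$ be the probability that the polygon
has a triangulation by open diagonals, and put
\[
p_c=\inf\{p:\liminf_{n\to\infty}\varphi_n(p)>0\}.
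\]
Our main result is that triangulations survive at the threshold.

\begin{thm}\label{T_main}
We have $\limsup_{n\to\infty}\varphi_n(p_c)>0$.
\end{thm}

The discontinuity is also visible in infinite volume. In {\it Catalan
percolation}, each edge $\{i,j\}\subset\Z$ of length $j-i\ge2$ is open
independently with probability $p$. An edge $\{i,j\}$ is {\it occupied} if it has
length $1$, or if it is open and $\{i,k\}$ and $\{k,j\}$ are occupied for some
$i<k<j$. Thus an open edge $\{i,j\}$ is occupied exactly when the polygon
$i,i+1,\ldots,j$ can be triangulated. Let $\beta_n=\beta_n(p)$ be the probability
that none of the edges $\{1,3\},\ldots,\{1,n+2\}$ is occupied.

\begin{thm}\label{T_degree}
For $p<p_c$, the expected number of occupied edges at a vertex is finite. At
$p=p_c$, almost surely, every vertex is in infinitely many occupied edges.
Moreover, for some $a>0$ and all large $n$,
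\[
1/(20n)\le\beta_n(p_c)\le n^{-a}.
\]
\end{thm}

Finally, the transition takes place in a polynomially small window.

\begin{thm}\label{T_window}
There is a constant $c>0$ such that, for all large $n$,
\[
\varphi_n(p_c-n^{-c})\le e^{-\sqrt n}
\qquad\text{and}\qquad
\varphi_n(p_c+n^{-c})\ge1-n^{-c}.
\]
\end{thm}

We do not prove that $\liminf_n\varphi_n(p_c)>0$ or that
$\limsup_n\varphi_n(p_c)<1$, although we expect both. The value of $p_c$ and the
true exponents also remain open.

\subsection{Previous results}

Gravner and Kolesnik \cite{GK23} introduced Catalan percolation and showed that
$1/4\le p_c<1$. The upper bound comes from restricting the dynamics to oriented
percolation. Archer, Hartarsky, Kolesnik, Olesker-Taylor, Schapira and Valesin
\cite{AHKOSV} proved that $p_c$ is larger than $0.254$ and strictly smaller than
the oriented percolation threshold. Kolesnik, Zakharov and Zhukovskii \cite{KZZ}
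rephrased the model in terms of triangulations, and obtained $p_c<1/2$ by
comparing an ear clipping algorithm with a random walk. We use their point of view
throughout.

On the basis of simulations, it is predicted in \cite{AHKOSV} that
$\varphi_n(p)$ converges to the indicator of $p>p_c$, with the possible exception
of $p=p_c$. It is noted there that oriented percolation has no such exception, by
the theorem of Bezuidenhout and Grimmett \cite{BG90}. Theorem \ref{T_window} is a
quantitative form of the prediction, and Theorem \ref{T_main} shows that $p_c$ is
indeed an exception.

\subsection{Our strategy}

Clipping ears from a fixed vertex gives a renewal process, whose increments have
tail $\beta_n$ (Section \ref{S_clip}). If $\beta_n$ decays slowly, then many
vertices can only be reached by long diagonals, and so any triangulation contains
a long ladder. Cutting along a rung leaves two triangulated polygons. In each of
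them, the position of the cut can almost be recovered from the configuration
(Section \ref{S_tips}). By rotational symmetry, such a position is unlikely to be
at a prescribed place. This makes ladders so costly that $\varphi_n$ must decay
exponentially (Section \ref{S_below}).

If $\beta_n$ decays polynomially, then a small increase in $p$ gives a negative
drift to ear clipping with a long look-ahead (Section \ref{S_above}). This proves
Theorems \ref{T_degree} and \ref{T_window}. It also shows that the method of
\cite{KZZ} comes within $n^{-c}$ of $p_c$ when it may look $n$ vertices ahead.

For Theorem \ref{T_main}, we clip ears until about $r$ vertices remain, and then
ask for these to be triangulated. Summed over starting points $r$ apart, the
expected number of successes is much larger than $\varphi_r$. If successes rarely
occur together, then $\varphi$ grows with the scale, and so cannot tend to $0$.
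Most of the work in Sections \ref{S_close} and \ref{S_at} goes into controlling
simultaneous successes.

\subsection{Related works}

The classical example of a discontinuous transition in one dimension is
long-range percolation with inverse square decay, due to Aizenman and Newman
\cite{AN86}. A threshold similar to ours, for non-crossing perfect matchings, is
studied non-rigorously by Lokhov, Valba, Tamm and Nechaev \cite{LVTN}.

Several of our tools adapt known ideas. The entropy estimate in Lemma
\ref{L_tips} follows the approach of Shmerkin \cite{Shm12} to mean porosity. The
comparison of cutting with gluing is in the spirit of Madras \cite{Mad95}, and
the use of cyclic shifts goes back to fluctuation theory \cite{Spi56}. Lemma
\ref{L_var} and its iteration are analogues of the differential inequality of
Hutchcroft \cite{Hut20} for cluster volumes. Lemma \ref{L_insert} is a form of
the level-one inequality of Talagrand \cite{Tal96}. We prove all the versions
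that we need.

\section{Ear clipping and renewals}\label{S_clip}

Since $1/4\le p_c<1/2$, we assume that $p\in[1/5,3/4]$, and put $q=1-p$. The
letters $c,C$ denote positive absolute constants, which may change from line to
line. Intervals consist of integers. An edge is {\it within} a set if both of its
endpoints are in the set.

We use Harris's inequality \cite{Har60}, that increasing events are positively
correlated under a product measure. By Strassen's theorem \cite{Str65}, it
follows that a product measure can be coupled below the same measure conditioned
on an increasing event.

We regard a finite set of at least two integers as a convex polygon. All
triangulations use open diagonals only, and a polygon is {\it good} if it has
one. Polygons with two or three vertices are always good. An {\it arc} of a
polygon is a sequence of cyclically consecutive vertices, and its length is one
less than its number of vertices. An arc is {\it occupied} if it is good and its
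ends are joined by an open diagonal. The law of the diagonals of a polygon is
invariant under rotations and reflections. Gluing two good polygons along an open
diagonal shows that
\begin{equation}\label{E_glue}
\varphi_{b+b'-2}\ge p\,\varphi_b\varphi_{b'},\qquad b,b'\ge3.
\end{equation}

Let $\tau$ be the least $k\ge1$ such that $\{1,k+2\}$ is occupied, or $\infty$ if
there is none. Then $\beta_n=\P(\tau>n)$. We put
\[
S_n=\E(\tau\wedge n)=\sum_{k=0}^{n-1}\beta_k.
\]
To {\it clip} from an occupied edge $\{x,y\}$, we examine $y+1,y+2,\ldots$ in
turn, until we find $y'$ such that $\{x,y'\}$ is open and $\{x\}\cup[y,y']$ is
good. Then $\{x,y'\}$ is occupied. Only edges within $\{x\}\cup[y,y']$ are
revealed. If no edge ending beyond $y$ was revealed before, then $y'-y$ is an
independent copy of $\tau$. Starting from $y=x+1$ and iterating, we obtain a
renewal process of occupied neighbors of $x$. We call its points, including
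$x+1$, the {\it stops} of $x$.

We will also need a finite size criterion.

\begin{lem}\label{L_crit}
Let $L\ge1$ be an integer. If $(24L)^2\varphi_{m+2}\le e^{-4}$ for all
$m\in[L,4L]$, then $\varphi_{m+2}\le e^{-m/L}$ for all $m\ge L$.
\end{lem}

\begin{proof}
A triangulation with $m\ge4$ triangles has a diagonal with at least
$(m-1)/3\ge m/4$ triangles on each side, and there are at most $m^2$ diagonals.
Hence $x_m=(6m)^2\varphi_{m+2}$ satisfies
$x_m\le\max\{x_bx_{m-b}:m/4\le b\le3m/4\}$. By assumption $x_m\le e^{-m/L}$ on
$[L,4L]$, and this extends to all $m\ge L$ by induction.
\end{proof}

\section{Ladders and tips}\label{S_tips}

A vertex $v$ is an {\it $n$-cut point} if $\{v-1,v+1\}$ is closed and no occupied
edge at $v$ has length in $[2,n+1]$. This has probability $q\beta_n^2$, and
depends only on the edges within $[v-n-1,v+n+1]$. Suppose that such a $v$ lies
strictly inside a triangulated interval with at least four vertices. Since $v$
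cannot be clipped as an ear, it is in a diagonal of the triangulation, and this
diagonal has length at least $n+2$. In particular, no occupied edge of length at
most $n$ has an $n$-cut point strictly inside it.

An {\it $n$-ladder} is a nonempty family of nested open edges $\{i,j(i)\}$,
$i\in A$, from one triangulation of an interval, whose left endpoints $i$ are
distinct $n$-cut points. The edge joining the ends of the interval is allowed.
Each such {\it rung} splits the interval into an {\it inner} polygon $[i,j(i)]$
and an {\it outer} polygon. We give the outer polygon the reversed orientation,
so that $i$ is followed by $i-1,i-2,\ldots$.

We now describe how the position of a cut can be recognized. Fix a power of two
$R\ge2^{10}$, an integer $J\ge1$ and a number $f\ge0$. The {\it scales} are
$h=R,2R,\ldots,2^{J-1}R$. A {\it window} is an arc with at most $R/4$ vertices. A
window $W$ with last vertex $v$ {\it passes} at scale $h$ if at least $4h$
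vertices of the polygon lie outside $W$, and:
\begin{itemize}
\item[(i)] some occupied arc of length at least $h/16$ lies within distance $h/4$
of $W$;
\item[(ii)] no occupied arc of length at least $h/16$ lies in $[v+h/2,v+4h]$.
\end{itemize}
A {\it tip} is a window that passes at all but at most $f$ scales. Being a tip is
increasing in the edges within the window. A tip also remains a tip if one of its
sides is replaced by an occupied arc, provided that it is still a window.

\begin{lem}\label{L_tips}
For every $\eps>0$ there is a constant $C_\eps$ such that, given $R$, $J$ and
$\Gamma\ge2$, we can choose $f$ with the following properties.
\begin{itemize}
\item[(a)] In any polygon with at most $2^JR$ vertices, the last vertices of the
tips can be covered by $2^{\eps J}\Gamma^{C_\eps}$ arcs with at most $R$ vertices
each.
\item[(b)] Let $n\ge2^JR/\Gamma$, and consider an $n$-ladder in an interval with
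at most $2^JR$ vertices. Suppose that any $R$ consecutive integers contain at
most $\Gamma2^{-J}|A|$ points of $A$. Then, for at least half of the $i\in A$,
every window containing $i$ is a tip, in both the inner and the outer polygon.
\end{itemize}
\end{lem}

\begin{proof}
We begin with (b). Call $x\in A$ {\it full} at scale $h$ if any $h/32$
consecutive integers within distance $8h$ of $x$ include a point of $A$. We claim
that, for each integer $z\ge1$, the average number of scales at which a point of
$A$ is not full is at most
\begin{equation}\label{E_full}
2^{4-z}J+C_z\log_2\Gamma.
\end{equation}

Translate $A$ into $[0,2^JR)$. Let $X$ and $V$ be independent and uniform on $A$
and $[0,2^JR)$, respectively. Number the binary digits of
$\lfloor(X+V)/R\rfloor$ by $0,\ldots,J$. Let $1-d_k$ be the entropy, in bits, of
digit $k$ given $V$ and the higher digits. Then $d_k\ge0$, and the assumption on
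$A$ gives $\sum_kd_k\le1+\log_2\Gamma$.

Let $h=2^kR$, with $6\le k\le J-z$, and let $D$ be the dyadic interval of length
$2^zh$ containing $X+V$. Except with probability $2^{4-z}$, it contains all
integers within distance $8h$ of $X+V$. In that case, if $X$ is not full, then
some dyadic subinterval of $D$ of length $h/64$ misses $A+V$. This last event is
determined by $V$ and $D$, and it forbids one value of the digits
$k-6,\ldots,k+z-1$. Its probability is therefore at most
$2^{z+6}(d_{k-6}+\cdots+d_{k+z-1})$. Summing over $k$ proves \eqref{E_full}.

The lengths $w(i)=j(i)-i$ satisfy $|w(i)-w(i')|\ge|i-i'|$, so \eqref{E_full} also
applies to the set of lengths. Suppose that $8h\le n$, and that $i$ and $w(i)$
are both full at scale $h$. In either polygon, $i$ is followed by $7h$
consecutive integers, among which cut points occur in every stretch of $h/32$.
This gives (ii) for every window containing $i$. In either polygon there is also
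a rung whose length differs from $w(i)$ by an amount in $[h/16,h/8]$. The region
between the two rungs is an occupied arc containing $i$, and this gives (i).

At most $3+\log_2\Gamma$ scales have $8h>n$. By Markov's inequality, (b) holds
with $f=\delta J+C_z'\log_2\Gamma$, where $\delta=2^{6-z}$.

For (a), suppose that two windows with last vertices $v<v'$ pass at scale $h$.
Then $v'-v\notin[h,2h)$, as otherwise the arc in (i) for $v'$ would violate (ii)
for $v$. Fix a set $T$ of scales, and consider the last vertices of windows that
pass at all other scales. A set of them with diameter less than $2h$ has diameter
less than $h$ if $h\notin T$, and in any case it splits into two sets of diameter
less than $h$. So they can all be covered by $2^{|T|}$ arcs with at most $R$
vertices. The total number of arcs needed is at most
\[
\sum_{k\le f}\binom Jk2^k\le\delta^{-f}(1+2\delta)^J,
\]
and (a) follows by taking $z$ large.
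\end{proof}

\section{Below the threshold}\label{S_below}

\begin{prop}\label{P_below}
There are $a>0$ and $n_0$ such that, if $\beta_n\ge n^{-a}$ for some $n\ge n_0$,
then $\varphi_N\le e^{-N/n^2}$ for all $N\ge n^2$.
\end{prop}

\begin{proof}
Let $L=\lceil n^{1+3a}\rceil$ and $N\in[L,5L]$. Take $R=2^{10}$,
$2^JR\in[N,2N)$, $\Gamma=n^{6a}$ and $\eps=1/10$ in Lemma \ref{L_tips}. If $a$ is
small and $n$ is large, then a polygon with at most $N$ vertices has at most
$n^{1/4}$ tips consisting of a single vertex.

Split $[n+2,N-n-1]$ into residue classes modulo $2n+3$. Each class has at least
$cn^{3a}$ vertices, and these are $n$-cut points independently, with probability
at least $qn^{-2a}$. By Chernoff's bound, there are at least $cn^{1+a}$ cut points
in this interval, except with probability $\exp(-n^{a/2})$.

Suppose that this is so, and that $[1,N]$ has a triangulation. Choose a diagonal
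at each of these cut points. It has a multiple of $n$ strictly inside it, and
there are $O(n^{3a})$ such multiples. Diagonals over a common point are nested.
Hence, possibly after a reflection, there is an $n$-ladder with at least
$cn^{1-2a}$ rungs, and Lemma \ref{L_tips}(b) applies to it. We obtain at least
$cn^{1-2a}$ open diagonals $\{i,j\}$ for which both polygons are good, have at
least $n$ vertices, and have $\{i\}$ as a tip.

Fix a diagonal, and let $b,b'\ge n$ be the sizes of its two polygons. These are
independent, and each is invariant under rotations. By \eqref{E_glue}, the
diagonal has the above properties with probability at most
\[
p\,\frac{\varphi_bn^{1/4}}{b}\,\frac{\varphi_{b'}n^{1/4}}{b'}
\le\varphi_Nn^{-3/2}.
\]
Markov's inequality now gives
\[
\varphi_N\le\exp(-n^{a/2})+CN^2n^{2a-5/2}\varphi_N.
\]
Since $N^2n^{2a-5/2}=O(n^{8a-1/2})$, we get $\varphi_N\le2\exp(-n^{a/2})$ for all
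$N\in[L,5L]$. The result follows by Lemma \ref{L_crit}.
\end{proof}

\section{Above the threshold}\label{S_above}

We first show that the loss of one edge can be repaired by a few clips.

\begin{lem}\label{L_var}
For all $n\ge1$, we have $\Var(\tau\wedge n)\le-CS_n\frac{d}{dp}S_n$.
\end{lem}

\begin{proof}
Reveal the edges within $[1,n+2]$ in order of right endpoint, breaking ties by
increasing length. Given the edges before $e$, let $D_e\ge0$ be the conditional
expectation of $\tau\wedge n$ if $e$ is closed, minus that if $e$ is open. By the
orthogonality of martingale increments and Russo's formula,
\[
\Var(\tau\wedge n)=pq\sum_e\E D_e^2,
\qquad
-\frac{d}{dp}S_n=\sum_e\E D_e.
\]
So it suffices to show that $D_e\le CS_n$. Fix the edges before $e=\{i,v\}$. We
may assume that $\{i,k\}$ and $\{k,v\}$ are occupied for some $i<k<v$, as
otherwise $D_e=0$.

First let $e$ be open. Then $\{\tau\le z\}=E_1\cup E_2$, where:
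\begin{itemize}
\item $E_1$ is the event that some $\{1,y\}$, with $3\le y\le z+2$, is occupied
without the use of $e$;
\item $E_2$ is the event that $\{1,y\}$ is open and $[1,i]\cup[v,y]$ is good, for
some $v\le y\le z+2$.
\end{itemize}
Let $\xi$ denote the states of the edges from $v$ to $[1,i-1]\cup[v+2,\infty)$.
Given all other edges, both events are increasing in $\xi$. By Harris's
inequality, the probability of their union does not decrease if $E_2$ is
evaluated with an independent copy $\xi'$ of $\xi$.

Now let $e$ be closed. Let $v'$ be the first stop of $v$ with open edges to both
$k$ and $i$. Let $v''$ be the first stop of $v'$ with an open edge to $v$. Then
$\{i,v'\}$, $\{v',v''\}$ and $\{v,v''\}$ are occupied. By Wald's identity, the
delay $d=v''-v-1$ satisfies $\E(d\wedge n)\le CS_n$.

Condition on everything revealed so far, with $d<\infty$, and let
$v'',v''+1,\ldots$ play the roles of $v+1,v+2,\ldots$. The edges among these
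vertices, and from them to $[1,v-1]$, are unrevealed. So are the edges from $v$
and from $v'$ to $[1,i-1]\cup[v''+1,\infty)$, and we use these as $\xi$ and
$\xi'$. If $E_1$ occurs using $v$, or $E_2$ occurs using $v'$, then
$\tau\le z+d$. Hence $\tau-d$ is stochastically at most the value of $\tau$ in the
open case, and $D_e\le\E(d\wedge n)$.
\end{proof}

\begin{prop}\label{P_boost}
There is a constant $c_0>0$ such that the following holds for all large $n$. If
$p\le1/2$ and $\beta_k(p)\le k^{-a}$ for all $k\in[n_0,n]$, then
$\beta_n(p+n^{-c_0})\le1/(20n)$.
\end{prop}

\begin{proof}
By Lemma \ref{L_var}, $k^2\beta_k\le S_k^2-C\frac{d}{dp}S_k^2$. Integrating over
$[p,p+\eps]$ and using monotonicity, we find that
\[
\beta_k(p+\eps)\le\frac{CS_k(p)^2}{\eps k^2}.
\]
Suppose that $\beta_k(p)\le Bk^{-b}$ for $1\le k\le n$, where $B\ge1$ and
$b\le3/4$. Then $S_k(p)\le5Bk^{1-b}$, and so
$\beta_k(p+\eps)\le CB^2k^{-2b}/\eps$ in the same range. Decreasing $a$, we may
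assume that $2^ma=3/2$ for an integer $m$. After $m$ iterations,
$\beta_n(p+m\eps)\le(C/\eps)^{2^m}n^{-3/2}$. It remains to take $c_0=2^{-m-2}$
and $m\eps=n^{-c_0}$.
\end{proof}

The next proof begins with the list algorithm of \cite{KZZ}, modified to look $n$
vertices ahead.

\begin{prop}\label{P_above}
If $\beta_n\le1/(20n)$, then $\varphi_N\ge1-CN^{-1/200}$ for all
$N\ge\max\{n^{800},2\}$.
\end{prop}

\begin{proof}
Keep a list of vertices, initially $(1,2,3)$, in which consecutive entries are
joined by occupied edges. If the list ends with $w,x,y$, then clip from
$\{x,y\}$, giving up after $n$ vertices. If this succeeds at $y'$, replace $y$ by
$y'$, and then delete $x$ if $\{w,y'\}$ is open. If it fails, append
$y+1,\ldots,y+n$.

The changes $\zeta$ in the length of the list are i.i.d. They equal $-1$ with
probability $p(1-\beta_n)$, $n$ with probability $\beta_n$, and $0$ otherwise.
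Hence $\E e^{\zeta/n}\le1-1/(30n)$. Each step uses at most $n$ vertices, and a
list of length $2$ is an occupied edge $\{1,j\}$ with $j\ge3$. It follows that
$\beta_k\le C\exp(-k/(30n^2))$ for all $k$.

We may assume that $N$ is large. Put $d=\lceil N^{1/200}\rceil\ge n^4$ and
$k=\lceil50\log d\rceil$. Except with probability $N\beta_d=O(1/d)$, each of the
first $N$ clips below advances by at most $d$.

We build $1=y_0<\cdots<y_{kd+1}$ so that $\{y_s,y_{s'}\}$ is occupied whenever
$0<s'-s\le2k$. To do so, let $y_{s+1}$ be the first stop of $y_s$ with open edges
to all $y_{s'}$ with $s-2k<s'<s$. Since $p^{-2k}\le25d^{161}$, the expected total
number of stops is $O(d^{163})$. So $y_{kd+1}\le d^{165}+1<N$, except with
probability $O(1/d)$.

Let $x_0$ be the last stop of $z_0=y_{kd+1}$ in $[1,N]$, and put
$x_s=(x_0+s)\wedge N$, so that $x_d=N$. Divide $y_1,\ldots,y_{kd}$ into $d$
consecutive groups of size $k$, numbered from the right. The edges from these
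groups to the $x_s$ are unrevealed. Except with probability
$d(1-p^2)^k\le1/d$, each group $s$ has a vertex $z_s$ with open edges to
$x_{s-1}$ and $x_s$. By induction, every $\{z_s,x_s\}$ is then occupied. As
$\{1,z_d\}$ and $\{z_d,N\}$ are occupied, $[1,N]$ is good.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T_degree} and \ref{T_window}]
For $p>p_c$, Proposition \ref{P_below} shows that $\beta_n<n^{-a}$ for all
$n\ge n_0$. For $p<p_c$, Proposition \ref{P_above} shows that
$\beta_n>1/(20n)$. Since $\beta_n$ is continuous in $p$, we obtain the bounds at
$p_c$. In particular, $\tau$ is almost surely finite there, and so every vertex
has infinitely many stops.

Let $n$ be large. Propositions \ref{P_boost} and \ref{P_above} give
$\varphi_N(p_c+n^{-c_0})\ge1-CN^{-1/200}$ for $N\ge n^{800}$. If
$p<p_c-n^{-c_0}$, the same propositions show that $\beta_k(p)>k^{-a}$ for some
$k\in[n_0,n]$. Then $\varphi_N(p)\le e^{-N/n^2}$ for $N\ge n^2$, by Proposition
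\ref{P_below}. So the expected degree is finite below $p_c$, and Theorem
\ref{T_window} follows on taking $n=\lfloor N^{1/800}\rfloor$.
\end{proof}

\section{Closing a polygon}\label{S_close}

From now on, $p=p_c$. Let $H(n)$ be the expected number of stops of $1$ in
$[2,n+1]$. This function is nondecreasing and subadditive. Wald's identity,
applied to $\tau\wedge n$, gives
\begin{equation}\label{E_Wald}
n\le H(n)S_n\le2n.
\end{equation}
Writing $H_t=H(2^t)$, and using Theorem \ref{T_degree}, we have
\begin{equation}\label{E_H}
H_t\le H_{t+1}\le2H_t,\qquad\beta_{2^t}\le2/H_t,\qquad H_t\ge c2^{at}.
\end{equation}
Define
\[
U=\{j:[1,j]\text{ is good}\},\qquad I_t=[2^t,2^{t+1}),\qquad
u_t=2^{-t}\sum_{\ell\in I_t}\varphi_\ell.
\]

In this section, we fix $r=2^t\ge4$, a nonempty set $\Lambda\subset I_t$ and an
integer $y\ge0$, and put $Z=|U\cap\Lambda|$. A good arc $[x-\ell+1,x]$ with
$\ell\in\Lambda$ is {\it late} if at least $y$ shorter arcs of this form, with the
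same $x$, are good. By reflection, the number of late arcs ending at a given
vertex is distributed as $(Z-y)_+$.

Let $n=2^s$. A {\it search} is a random set $\Sigma\subset[n,2n+2]$ of points at
least $r$ apart, such that the event $j\in\Sigma$ is determined by the edges
within $[1,j]$ and implies that $\{1,j\}$ is occupied. We call $1$ a {\it root}
of the polygon $[1,N]$ if, for some $j\in\Sigma$, the remaining arc
$j,\ldots,N,1$ is good and its number of vertices is in $\Lambda$. Other vertices
are declared roots by rotating this definition. A polygon with a root is good,
and has $n\le N<4n$ vertices.

\begin{lem}\label{L_close}
Let $2r\le R\le n$, $0<\alpha\le1$ and $T>0$. Suppose that
$\E|\Sigma|\ge\alpha T$ and $\E|\Sigma|^2\le8T^2$, and that the roots of any
polygon can be covered by $K$ arcs with at most $R$ vertices each. Then
\[
u_s+u_{s+1}\ge\frac{c\alpha^3T\,\E(Z-y)_+}{K\big(r+R\,\P(Z>y)\big)}.
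\]
\end{lem}

\begin{proof}
Put $B=32R\,\P(Z>y)/\alpha^2$. Let $E$ be the event that at most $B$ vertices in
$[2r,R]$ are last vertices of late arcs. Then $\P(E^c)\le\alpha^2/32$, and so
$\E[|\Sigma|;E]\ge\alpha T/2$ by the Cauchy--Schwarz inequality.

Call the root $1$ {\it special} if $E$ occurs and its remaining arc is late, and
extend this definition by rotation. For a given $N$, at most one $j\in\Sigma$
leaves a remaining arc of size in $\Lambda$. The diagonals of this arc are
independent of the edges within $[1,j]$. Therefore
\[
\sum_N\P(1\text{ is a special root of }[1,N])\ge\frac{\alpha T}2\,\E(Z-y)_+.
\]
Every special root is the last vertex of a late arc. Applying $E$ at the first
special root in each covering arc, we see that a polygon has at most $K(2r+B)$
special roots. By rotational symmetry, the $N$th term of the sum is at most
$K(2r+B)\varphi_N/N$. Summing over $n\le N<4n$ gives the result.
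\end{proof}

\begin{cor}\label{C_close}
If $s>t$ and $H_{s+1}\ge(1+\alpha)H_s$, with $\alpha>0$, then
\[
u_s+u_{s+1}\ge c\alpha^3\,\frac{H_s}{H_t}\,
\frac{\E(Z-y)_+}{2^t+2^s\P(Z>y)}.
\]
\end{cor}

\begin{proof}
Form $\Sigma$ from the stops of $1$ in $[n+2,2n+1]$, going from left to right and
skipping any stop that is less than $r$ beyond the last one chosen. For each
chosen $j$, the conditional expected number of stops in $[j,j+r)$ is $H_t$. With
$T=H_s/H_t$, it follows that $\E|\Sigma|\ge\alpha T$. Similarly, the conditional
expected number of chosen points from any one of them onward is at most
$H(n+r)/H_t\le2T$, and so $\E|\Sigma|^2\le8T^2$. Now apply Lemma \ref{L_close},
with $R=n$ and $K=4$.
\end{proof}

Given $M\ge1$, we will take $y=\lfloor M\,\E Z\rfloor$, so that
$\P(Z>y)\le1/M$. Let $\nu(\ell)=\varphi_\ell/\E Z$, which is a probability measure
on $\Lambda$. Let $\rho_\ell$ be the probability that an arc with $\ell$ vertices
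is late, given that it is good, and put
\[
\rho=\rho(M)=\sum_\ell\nu(\ell)\rho_\ell=\frac{\E(Z-y)_+}{\E Z}.
\]
The bounds above are useful when $\rho$ is large. When $\rho$ is small, we will
use the next lemma to show that inserting about $r$ new vertices into a large
good polygon rarely does harm. Let $\Phi(x)=x\sqrt{\log(e/x)}$. This function is
increasing and submultiplicative on $[0,1]$.

\begin{lem}\label{L_insert}
Let $[x-2r+1,x]$, for $x\in X$, be disjoint arcs of a polygon, and let $F$ be an
event that is increasing in the edges within each of them. For $x\in X$ and
$\ell\in\Lambda$, let $F_{x,\ell}$ be an event that does not depend on the edges
within $[x-\ell+1,x]$, and that implies $F$ whenever this arc is occupied. Then
\[
\frac1{|X|}\sum_{x,\ell}\nu(\ell)
\big[\P(F_{x,\ell}\setminus F)-\rho_\ell\P(F_{x,\ell})\big]
\le\frac{6M}{\sqrt{|X|}}\,\Phi(\P(F)).
\]
\end{lem}

\begin{proof}
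Fix $x$ and sample $\ell$ from $\nu$. Using the monotone coupling from Section
\ref{S_clip}, open further edges within $[x-\ell+1,x]$, so that this arc has its
conditional law given that it is occupied. Undo the change if the arc is now
late. Given $\ell$, this happens with probability $\rho_\ell$, independently of
$F_{x,\ell}$.

The final configuration has a density $g_x$ with respect to $\P$, which depends
only on the edges within $[x-2r+1,x]$. At most $y$ good arcs ending at $x$, with
size in $\Lambda$, are not late. Hence $g_x\le1+y/(p\,\E Z)\le6M$. The change
cannot destroy $F$, and on $F_{x,\ell}$ it produces $F$ unless it is undone. So
\[
\E[g_x-1;F]\ge\sum_\ell\nu(\ell)
\big[\P(F_{x,\ell}\setminus F)-\rho_\ell\P(F_{x,\ell})\big].
\]
The $g_x$ are independent with mean $1$. Put $Y=\sum_x(g_x-1)$. By Jensen's
inequality and Hoeffding's lemma, for all $\theta>0$,
\[
\theta\,\E[Y\mid F]\le\log\frac{\E e^{\theta Y}}{\P(F)}
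\le\frac{(6M\theta)^2|X|}8+\log\frac1{\P(F)}.
\]
Optimizing over $\theta$ completes the proof.
\end{proof}

\section{At the threshold}\label{S_at}

We now prove Theorem \ref{T_main}. Suppose, for a contradiction, that
$\varphi_n(p_c)\to0$.

\subsection{Choosing a scale}

Define
\[
\tu_t=2^{-t}\sum_{\ell\in I_t}\varphi_\ell\log^{100}(e/\varphi_\ell)\ge u_t,
\qquad
Q_t=\sum_{x=0}^t2^{x-t}(H_t/H_x)^2\ge1.
\]
The logarithm in $\tu_t$ will absorb the one in $\Phi$, and $Q_t$ will measure
the clustering of cut points. Put $\eta=a/16$. Since $\tu_t$ is bounded,
\eqref{E_H} shows that the positive sequence
\[
2^{\eta t}\,\tu_t\,Q_t^{-7/8}H_t^{-1/8}
\]
tends to $0$. So there are infinitely many $t$ at which it is at least as large
as all of its later values. {\it From now on, $t\to\infty$ along such values.}

Let $s\ge t$ and $D=H_s/H_t$. Splitting the sum $Q_s$ at $x=t$, and using
\eqref{E_H}, we have $Q_s\le D(Q_t+s-t)$ and $Q_s\le D^2(2^{t-s}Q_t+2)$. By the
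choice of $t$, it follows that
\begin{align}
\tu_s&\le(s-t+1)\,2^{-\eta(s-t)}(H_s/H_t)\,\tu_t,\label{E_U1}\\
\tu_s&\le3\cdot2^{-\eta(s-t)}(H_s/H_t)^2\min\{Q_t,2^{s-t}\}^{-7/8}\,\tu_t.
\label{E_U2}
\end{align}

There is some $\lambda\in\{1,2,4,\ldots\}$ such that the set
\[
\Lambda=\{\ell\in I_t:\lambda\le\log(e/\varphi_\ell)<2\lambda\}
\]
contributes at least a fraction $1/(2\lambda)$ of $\tu_t$. Since
$\varphi_n\to0$, we have $\lambda\to\infty$. In the notation of Section
\ref{S_close},
\begin{equation}\label{E_level}
\E Z\ge\frac{r\,\tu_t}{(2\lambda)^{101}},
\qquad
\max_\ell\nu(\ell)\le\frac{e^{1-\lambda}}{\E Z}.
\end{equation}

Call $s>t$ {\it active} if $H_{s+1}\ge(1+(s-t)^{-2})H_s$. By a diagonal argument,
after passing to a subsequence, one of the following holds.
\begin{itemize}
\item {\bf No gap:} For every $\gamma>0$ there is a $\gamma'>0$ such that
$[t+\gamma'\lambda,t+\gamma\lambda]$ contains an active value for all large $t$.
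\item {\bf Gap:} For some $\gamma>0$ and $t<t_1=t+o(\lambda)$, the interval
$[t_1,t+\gamma\lambda]$ contains no active value.
\end{itemize}
We will contradict \eqref{E_U1} in the first case, and \eqref{E_U2} in the
second.

\subsection{The case of no gap}

We can choose active values $s_i=t+\sigma_i$, for $i=3,2,1$ in turn, with each
$\sigma_i=\Theta(\lambda)$ and
\[
\sigma_3\le\lambda/2,\qquad\sigma_2\le\eta\sigma_3/20,\qquad
\sigma_1\le\sigma_2/4.
\]
Put $M=2^{\sigma_1}$. If $\rho\ge1/10$, then Corollary \ref{C_close} and
\eqref{E_level} give
\[
u_{s_1}+u_{s_1+1}\ge2^{-o(\lambda)}(H_{s_1}/H_t)\,\tu_t,
\]
contrary to \eqref{E_U1}. So $\rho<1/10$ for all large $t$. We will use this to
find many late arcs at a larger scale.

By Corollary \ref{C_close} with $y=0$, some $s\in\{s_2,s_2+1\}$ has
$u_s\ge2^{-\sigma_2-o(\lambda)}\tu_t$. Increase $s$ by one for as long as
$u_{s+1}>4u_s$. Since \eqref{E_U1} gives $u_s\le(s-t+1)2^{s-t}\tu_t$, this ends
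with $s-t\le4\sigma_2$. Writing $m=2^{s-t}$, we then have
\begin{equation}\label{E_mid}
u_{s+1}\le4u_s,\qquad u_s\ge m^{-2}\tu_t,\qquad
\tu_s+\tu_{s+1}\le m^2\tu_t,\qquad M\le m^{1/4}.
\end{equation}
As $\Phi(x)\le m^{1/10}x+m^{-4}x\log^{100}(e/x)$, it follows that
\[
\sum_{N\in I_s\cup I_{s+1}}\Phi(\varphi_N)\le Cm^{1/10}2^su_s.
\]

For each such $N$, apply Lemma \ref{L_insert} to $F=\{N\in U\}$, with $|X|=m/2$.
If $N-\ell+2\in I_s$, let $F_{x,\ell}$ be the event that the polygon is good
after the interior of $[x-\ell+1,x]$ is deleted. Otherwise, let $F_{x,\ell}$ be
empty. Rotating the deleted vertices to the end, and summing over $N$, we obtain
\[
\sum_{j\in I_s}\sum_\ell\nu(\ell)\,\P(j\in U,\ j+\ell-2\notin U)
\le(\rho+o(1))2^su_s\le2^su_s/4.
\]
Hence the expected number of $j\in U\cap I_s$ with
$\nu\{\ell:j+\ell-2\in U\}\ge1/2$ is at least $2^su_s/2$. By \eqref{E_level},
whenever there is such a $j$, the set $U\cap(I_s\cup I_{s+1})$ has at least
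$y_0=e^{\lambda-1}\E Z/2$ elements.

Put $y'=\lfloor y_0/4\rfloor$. It follows that, for some $s'\in\{s,s+1\}$, the
variable $Z'=|U\cap I_{s'}|$ satisfies $\E(Z'-y')_+\ge2^su_s/8$. On the other
hand, by \eqref{E_level} and \eqref{E_mid},
\[
\P(Z'>y')\le C2^su_s/y_0\le Cm^3\lambda^{101}e^{-\lambda}\le2^{-\lambda/2}.
\]
We now apply Corollary \ref{C_close} at $s_3$, with $s'$, $I_{s'}$ and $y'$ in
place of $t$, $\Lambda$ and $y$. This gives
\[
u_{s_3}+u_{s_3+1}\ge2^{-o(\lambda)}(H_{s_3}/H_s)\,u_s
\ge2^{-o(\lambda)}m^{-3}(H_{s_3}/H_t)\,\tu_t.
\]
Since $m^3\le2^{3\eta\sigma_3/5}$, this contradicts \eqref{E_U1}.

\subsection{Crossing a gap}

Let $t_2=t+\lceil\gamma\lambda/2\rceil$ and $n_2=2^{t_2}$. Since
$\prod_{k\ge1}(1+k^{-2})<4$, we have $H_{t_2+4}\le4H_{t_1}$. In particular,
$H_{t_2+4}\le4H_{t_2}$ and $H_{t_2}=2^{o(\lambda)}H_t$. By \eqref{E_Wald},
\[
15n_2\beta_{n_2}\ge S_{16n_2}-S_{n_2}\ge2n_2/H_{t_2}.
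\]
As $\beta_k\to0$, there is a least $s\ge t_2$ with
$\beta_{2^{s+1}}\le(1-(s-t)^{-2})\beta_{2^s}$. Put $n=2^s$ and
$\mu=s-t\ge\gamma\lambda/2$. Then $\beta_n\ge\beta_{n_2}/2$, and so, by
\eqref{E_H},
\begin{equation}\label{E_flat}
2^{-o(\mu)}/H_t\le\beta_n\le\beta_r\le2/H_t,\qquad H_s=2^{o(\mu)}H_t.
\end{equation}

Let $m$ be the least power of two that is at least $\min\{2^{10}Q_t,2^\mu\}$. Put
$R=mr\le n$ and $u^*=\tu_{s-1}+\tu_s+\tu_{s+1}$. By \eqref{E_U2} and
\eqref{E_level}, we have $u^*\le2^{-\eta\mu+o(\mu)}m^{-7/8}\E Z/r$. We will reach
a contradiction by proving that
\begin{equation}\label{E_goal}
u^*\ge2^{-\eta\mu/2-o(\mu)}m^{-7/8}\,\E Z/r.
\end{equation}

\smallskip
{\bf Finding a ladder.} Let $A_0$ be the set of $n$-cut points in $[1,n]$ that
are left endpoints of occupied edges with length in $[n+2,2n+1]$. Then
\[
\E|A_0|=qn\beta_n(\beta_n-\beta_{2n})\ge qn\beta_n^2/\mu^2.
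\]
Take such an edge at the leftmost point of $A_0$, and triangulate the interval
under it. Every other point of $A_0$ is in a diagonal of length at least $n+2$.
This diagonal must go to the right, and so it passes over $n+1$. Hence any
nonempty subset of $A_0$ is the set of left endpoints of an $n$-ladder, whose
rungs have lengths in $[n+2,2n+1]$.

Define $J$ by $2^JR=4n$. We claim that, for some $4\le\Gamma=2^{o(\mu)}$, there is
a random set $A\subset A_0$ with $\E|A|\ge\E|A_0|/4$, such that any $R$
consecutive integers contain at most $\Gamma2^{-J}|A|$ of its points. If $R=n$,
we take $A=A_0$ and $\Gamma=4$.

Otherwise, $R\ge rQ_t$. If $x$ and $x+k$ are $n$-cut points, with $2\le k<R$,
then neither has an occupied edge of length in $[2,k/2]$ toward the other, or of
length in $[2,n+1]$ away from the other. These four events are independent. By
\eqref{E_H}, the expected number of pairs $x\le x'<x+R$ in $A_0$ is thus at most
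\[
Cn\beta_n^2\sum_{k<R}\beta_k^2\le Cn\beta_n^2(rQ_t+R)/H_t^2
\le\frac{y_1}2\,\E|A_0|,
\]
where, by \eqref{E_flat}, we can take $y_1=2^{o(\mu)}(R/n)\E|A_0|$. Discard the
$x\in A_0$ with $|A_0\cap[x,x+R)|>y_1$. Let $A$ be the remaining set if it has at
least $\E|A_0|/4$ points, and let $A$ be empty otherwise. This proves the claim.

\smallskip
{\bf The search.} Define tips by Lemma \ref{L_tips}, with these $R$, $J$ and
$\Gamma$, and with $\eps=\eta/2$. Let $\Sigma$ consist of the least
$j\in[n,2n+2]$, if there is one, such that $\{1,j\}$ is occupied and every window
containing $1$ is a tip of $[1,j]$. Put $\alpha=\P(\Sigma\ne\emptyset)$.

The edges from $1$ to the left, and the edge $\{0,2\}$, play no part in $\tau$ or
$\Sigma$. So Lemma \ref{L_tips}(b) and translation invariance give
\[
q\beta_n\,\P(\tau>n,\ \Sigma\ne\emptyset)\ge\frac{\E|A|}{2n}
\ge\frac{q\beta_n^2}{8\mu^2}.
\]
The event $\Sigma\ne\emptyset$ is increasing in the edges within $[1,r+2]$, since
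condition (ii) does not involve them. The event $\tau>r$ is decreasing, and
depends only on these edges. By Harris's inequality,
$\P(\tau>r,\ \Sigma\ne\emptyset)\le\alpha\beta_r$. With \eqref{E_flat}, we
conclude that $\alpha=2^{-o(\mu)}$.

The remaining arc of a root is a tip, as it replaces the side $\{j,1\}$, which is
a tip of $[1,j]$. By Lemma \ref{L_tips}(a), in any polygon with at most $4n$
vertices, the last vertices of tips can be covered by
$K=2^{\eta\mu/2+o(\mu)}$ arcs with at most $R$ vertices. The same is therefore
true of the roots.

Put $M=m^{1/4}$. If $\rho\ge m^{-1/8}$, then Lemma \ref{L_close}, with $T=1$,
gives
\[
u^*\ge\frac{c\alpha^3m^{-1/8}\,\E Z}{Kr(1+m^{3/4})},
\]
and \eqref{E_goal} holds. So we may assume that $\rho<m^{-1/8}$.

\smallskip
{\bf Inserting vertices into a tip.} Let $k\in[n/2,2n+2]$ and $1\le w\le R/4$.
Consider a polygon made of a given window with $w$ vertices and $k$ further
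vertices. Let $F(k,w)$ be the event that the polygon is good and the window is a
tip. By rotational symmetry,
$\P(F(k,w))\le\varphi_{k+w}\min\{1,2KR/n\}$, and this minimum is at least
$2^{-\mu}$. Hence
\[
\sum_{k,w}\Phi\big(\P(F(k,w))\big)\le G,\qquad\text{where }G=C\sqrt\mu\,KR^2u^*.
\]

Put $R'=R/32$. Sample $\ell$ from $\nu$, and insert $\ell-2$ new vertices, with
independent edges, just before the last $x$ vertices of the window. Let
$\Delta(k,w,x)$ be the probability that $F(k,w)$ holds before the insertion and
$F(k,w+\ell-2)$ fails after it.

Apply Lemma \ref{L_insert} to each $F(k,w')$ with $R'\le w'\le R/4$, using $m/64$
arcs that partition the last $R'$ vertices of the window. For $F_{x,\ell}$, take
the event $F(k,w'-\ell+2)$ in the polygon with the interior of the relevant arc
deleted. Summing over $k$ and $w'$, we find that there is an $x\in[1,R')$ with
\begin{equation}\label{E_harm}
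\sum_k\sum_{w=R'}^{5R'}\Delta(k,w,x)\le(\rho+CMm^{-1/2})G\le Cm^{-1/8}G.
\end{equation}

It remains to compare this with the search. Fix a configuration in which
$\Sigma=\{j\}$. For $b\in[R',2R')$, let $V_b$ be the set of $N\in[j,j+2R']$ such
that $[1,N]$ is good and the window $[j-b,N]\cup[1,x]$ is a tip of it. Call $N$ a
{\it start} if $1$ is a root of $[1,N]$. Every start is in $V_b$, and all starts
lie among $r$ consecutive integers in $[j,j+2r]$.

From each start, run a random walk for $m/64$ steps, with increments $\ell-2$,
where $\ell$ has law $\nu$. These walks stay in $[j,j+2R']$. As the increments
are at least $r-2$, the expected total number of visits to any given integer is
at most $2$. Each walk either steps out of $V_b$ or visits it at least $m/64$
times. So the number of starts is at most
\[
2\sum_{N\in V_b}\nu\{\ell:N+\ell-2\in[j,j+2R']\setminus V_b\}
+\frac{128}m|V_b|.
\]

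Now sum over $b$, and take expectations over the configuration. The expected
number of starts is $\alpha\,\E Z$. For a given $j$, distinct pairs $(b,N)$ give
distinct sizes $(k,w)$, all in the range of \eqref{E_harm}. Since $x$ is fixed,
$(k,w)$ determines the polygon and its window without reference to $j$. Therefore
\[
R'\alpha\,\E Z\le Cm^{-1/8}G+128G/m\le Cm^{-1/8}\sqrt\mu\,KR^2u^*.
\]
As $R=mr$, this is \eqref{E_goal}. Both cases are thus impossible, and Theorem
\ref{T_main} is proved. \qed

\end{document}
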